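\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\Khat}{\widehat{K}}
\newcommand{\Kt}{\widetilde{K}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{An exchange law for the $K$-types of simple modules}
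\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 22E46, 17B10; Secondary: 05B35, 52B40}
\keywords{$K$-type, Harish-Chandra module, highest weight module, jump
system, M-convex set, Weyl polytope, Brauer algebra}

\begin{abstract}
The weights of a simple highest weight module are the lattice points of a
polyhedron whose edges are parallel to roots. We prove a counterpart in
which the torus is replaced by a nonabelian group $K$. For every
irreducible admissible representation of a real classical group, the
highest weights of the $K$-types satisfy the two-step exchange axiom of
jump systems, subject to a necessary proviso for even orthogonal factors
of $K$. The same holds for all simple modules over almost commutative
superalgebras generated by tensors of degree at most two. This includes
branching to Levi subalgebras, the classical Lie superalgebras, Weyl
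algebras, and Yangians.

In type $A$ we deduce that root strings of $K$-types are unbroken, and
that in every box of dominant weights the $K$-types are exactly the
lattice points of a generalized permutohedron. We also prove a
local-to-global principle for minimal $K$-types, and extend the theorem
of Parthasarathy, Ranga Rao, and Varadarajan on smallest components to
all irreducible admissible representations of $GL(n,\mathbb{C})$. The
proofs use no character formulas and no classification of simple modules.
\end{abstract}
\maketitle

\section{Introduction}

A basic way to study an infinite-dimensional module is to restrict it to
a reductive group $K$ that acts locally finitely, and to ask which
irreducible representations of $K$ occur. When $K$ is a maximal torus
these are the weights. For simple highest weight modules Khare \cite{Kh1}
showed that the weights are the lattice points of a convex polyhedron,
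and in \cite{Kh2} he determined the inclusions among its faces and a
minimal system of inequalities. Dhillon and Khare \cite{DK} treated
Kac--Moody algebras, and Dimitrov, Mathieu, and Penkov \cite{DMP} studied
the supports of general simple weight modules.

Much less is known when $K$ is not abelian. The principal case is that of
an irreducible representation of a real reductive group, with $K$ the
complexified maximal compact subgroup. Describing the support of the
$K$-multiplicity function is the first of the questions that Vogan lists
in \cite{Vo2}. Any one multiplicity can be computed, as an alternating
sum involving Kazhdan--Lusztig--Vogan polynomials, but such sums say
little about where they vanish. General information about the support
concerns mainly its lowest elements and its behavior at infinity, such as
its asymptotic cone \cite{KV} and the pencils it contains \cite{Vo1}.
Even finite-dimensional modules are hard. For a complex group their
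$K$-types are the components of a tensor product, the subject of the
saturation theorems in type $A$ \cite{KT} and type $D$ \cite{OAI}.

We prove a law that governs the entire set of $K$-types when $K$ is
classical. Label the $K$-types by Young diagrams, and suppose that two
diagrams $\nu, \nu'$ occur in a simple module. Add or remove one box of
$\nu$, in any way that gives a diagram closer to $\nu'$. Then at most one
more such move leads to a diagram that again occurs in the module. This
is Theorem \ref{TA}, where the exact statement for even orthogonal groups
can also be found. For example, an irreducible admissible representation
of $GL(4,\C)$ that contains the $K$-types $(3,3,0,0)$ and $(4,1,1,0)$
must contain both $(4,2,0,0)$ and $(3,2,1,0)$.

The law is the axiom by which Bouchet and Cunningham \cite{BC} define
jump systems, read inside the set of dominant weights. For a torus in
type $A$ it is equivalent to being the set of lattice points of a
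polyhedron with a submodular system of inequalities. So it is a direct
extension of the polyhedral description of weights. Convexity itself does
not extend, as the examples in Section \ref{S4} show.

Theorems \ref{TB} and \ref{TC} draw consequences for root strings,
half-space representations, and minimal $K$-types. All three theorems
hold for a wide class of algebras, and none of them assumes unitarity or
finite multiplicities.

\subsection*{Organization}
Section \ref{S2} fixes notation and recalls the results that motivate our
questions. The three main theorems are stated in Section \ref{S3}, and
proved in Sections \ref{S4}, \ref{S5}, and \ref{S6} respectively.
Section \ref{S7} applies them to real groups, highest weight modules,
superalgebras, and Hecke algebras.

\section{Notation and preliminary results}\label{S2}

We work over $\C$. A \emph{classical group} is a finite product $K$ of
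groups $GL(n)$, $Sp(2n)$, $O(n)$, and $SO(2n)$. The irreducible
representations of these factors are labeled by the following vectors
$\nu \in \Z^n$:
\[
\begin{array}{ll}
GL(n): & \nu_1 \geq \dots \geq \nu_n;\\
Sp(2n): & \nu_1 \geq \dots \geq \nu_n \geq 0;\\
O(n): & \text{partitions with at most $n$ boxes in the first two
columns};\\
SO(2n): & \nu_1 \geq \dots \geq \nu_{n-1} \geq |\nu_n|.
\end{array}
\]
Concatenating labels identifies the set $\Khat$ of irreducible
representations of $K$ with a subset of some $\Z^N$. We write $V_\nu$ for
the representation with label $\nu$, $\epsilon_1, \dots, \epsilon_N$ for
the standard basis, and
\[
\| \nu \| := \sum_i |\nu_i|, \qquad \nu(I) := \sum_{i \in I} \nu_i \quad
(I \subset [N] := \{ 1, \dots, N \}).
\]
An irreducible representation of $O(n)$ stays irreducible over
$\lie{so}_n$, unless $n = 2k$ and its diagram has exactly $k$ rows. In
that case it is the sum of the two representations of $SO(2k)$ with
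labels $(\nu_1, \dots, \nu_{k-1}, \pm \nu_k)$, and it is induced from
either one.

An \emph{elementary} representation of $K$ is the defining representation
of one factor, or its dual. If $U$ is elementary, then
\begin{equation}\label{Epieri}
U \otimes V_\nu \cong \bigoplus_{s \,:\, \nu + s \in \Khat} V_{\nu + s}.
\end{equation}
Here $s$ runs over the vectors $\epsilon_i$ belonging to the factor if
$U$ is the defining representation of $GL(n)$, over the $-\epsilon_i$ if
$U$ is its dual, and over the $\pm \epsilon_i$ in the remaining,
self-dual, cases. See \cite{GW,We} for these facts and for the first
fundamental theorem of invariant theory.

\begin{defn}
Two labels $\nu, \eta \in \Khat$ are \emph{adjacent} if $\| \nu - \eta \|
= 1$, and a \emph{walk} is a sequence of consecutively adjacent labels.
Given $\nu, \nu' \in \Khat$, a \emph{$(\nu,\nu')$-step} is a vector $s =
\pm \epsilon_i$ such that $\nu + s \in \Khat$ and $\| \nu + s - \nu' \| <
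\| \nu - \nu' \|$.
\end{defn}

\begin{lemma}\label{Lwalk}
Any $\nu, \nu' \in \Khat$ are joined by a walk of length $\| \nu - \nu'
\|$.
\end{lemma}

\begin{proof}
Work one factor at a time. For $GL(n)$, $Sp(2n)$, and $O(n)$, descend
from $\nu$ to the coordinatewise minimum of $\nu$ and $\nu'$, starting
with the last coordinate. Then ascend to $\nu'$, starting with the first.
For $SO(2n)$ we may assume $\nu'_n \geq 0$ by symmetry. If $\nu_n < 0$,
raise it to $0$. Then proceed as before.
\end{proof}

If $K = GL(1)^N$ then $\Khat = \Z^N$. A nonempty set $S \subset \Z^N$ is
a \emph{jump system} \cite{BC} if, for all $\nu, \nu' \in S$ and every
$(\nu,\nu')$-step $s$, either $\nu + s \in S$, or $\nu + s + t \in S$ for
some $(\nu+s, \nu')$-step $t$. The bases of a matroid, the degree
sequences of the subgraphs of a graph, and the supports of stable
polynomials \cite{Br} are examples. A jump system on which $\nu([N])$ is
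constant is called \emph{M-convex}. Such sets have no holes.

\begin{theorem}[see Murota, {\cite[Chapter 4]{Mu}}]\label{Tmurota}
Let $S \subset \Z^N$ be M-convex, and put $\rho(I) := \sup_{\nu \in S}
\nu(I) \in \Z \cup \{ +\infty \}$. Then $\rho$ is submodular,
\[
\conv_\R S = \{ x \in \R^N : x([N]) = \rho([N]),\ x(I) \leq \rho(I)\
\forall I \subset [N] \},
\]
and $S = \Z^N \cap \conv_\R S$.
\end{theorem}

A polyhedron of this form is called a \emph{base polyhedron}, or a
generalized permutohedron when it is bounded. The Weyl polytopes of
$GL(n)$ are examples. Their role for infinite-dimensional modules is
played by the polyhedra in the next result.

\begin{theorem}[Khare, \cite{Kh1,Kh2}]\label{Tkhare}
Let $L(\lambda)$ be a simple highest weight module over a semisimple Lie
algebra with root lattice $Q$. Then $\conv_\R \wt L(\lambda)$ is a
polyhedron whose edges are parallel to roots, and $\wt L(\lambda) =
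(\lambda + Q) \cap \conv_\R \wt L(\lambda)$.
\end{theorem}

For nonabelian $K$, the model results concern the finite-dimensional
simple modules over $\lie{k} \oplus \lie{k}$, where $\lie{k}$ is the Lie
algebra of $K$. We state them for $GL(n)$.

\begin{theorem}\label{Ttensor}
Let $K = GL(n)$ and $\lambda, \xi \in \Khat$.
\begin{enumerate}
\item {\rm (Knutson--Tao, \cite{KT}.)} The labels occurring in $V_\lambda
\otimes V_\xi^*$ are the integer points of a convex polytope.
\item {\rm (Parthasarathy--Ranga Rao--Varadarajan, \cite{PRV}.)} The
decreasing rearrangement of $\lambda - \xi$ is the least of these labels
in the dominance order.
\end{enumerate}
\end{theorem}

These results suggest three questions.
(1) Is there a law obeyed by the $K$-types of \emph{every} simple module?
(2) How much of the polyhedral description of weights carries over to
$K$-types?
(3) Do least components exist for infinite-dimensional simple modules,
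and how are they recognized?
Theorems \ref{TA}, \ref{TB}, and \ref{TC} address these in turn.

\section{Main results}\label{S3}

We first specify the algebras and modules under consideration.

\begin{defn}\label{Dalg}
Let $K$ be a classical group.
\begin{enumerate}
\item A \emph{classical $K$-algebra} is a unital associative superalgebra
$A$ on which $K$ acts by even automorphisms, together with a family of
$K$-stable subspaces $P_a$ generating $A$, and integers $d_a \geq 0$,
such that:
\begin{itemize}
\item each $P_a$ is purely even or purely odd, and is a quotient of a
tensor product of at most two elementary representations;
\item the supercommutator $[P_a, P_b]$ lies in the sum of the products
$P_{c_1} \cdots P_{c_l}$ with $l \geq 0$ and $d_{c_1} + \dots + d_{c_l} <
d_a + d_b$.
\end{itemize}

\item The algebra is \emph{balanced} if all factors of $K$ are general
linear groups, and each $P_a$ is a quotient of $\C$ or of some $V \otimes
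W^*$, with $V,W$ defining representations of factors of $K$.

\item An \emph{$(A,K)$-module} is an $A$-module $X$ with a locally finite
algebraic action of $K$, such that $A \otimes X \to X$ is equivariant. It
is \emph{simple} if it is nonzero and has no proper nonzero subspace
stable under both $A$ and $K$. For supermodules it suffices to consider
graded subspaces. The \emph{spectrum} of $X$ is
\[
\spec X := \{ \nu \in \Khat : \Hom_K(V_\nu, X) \neq 0 \}.
\]

\item A label $\nu' \in \Khat$ is \emph{unambiguous} if its component in
each factor $O(2k)$ does not have exactly $k$ rows, and its component in
each factor $SO(2k)$ has nonzero last coordinate.
\end{enumerate}
\end{defn}

The basic example is $A = U(\lie{g})$, with all $d_a = 1$, where $K$ acts
on the Lie superalgebra $\lie{g}$ through tensors of degree at most two.
The Harish-Chandra modules of all real classical groups are of this kind;
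see Section \ref{S7}. Our first theorem is the exchange law.

\begin{utheorem}\label{TA}
Let $A$ be a classical $K$-algebra and $X$ a simple $(A,K)$-module.
Suppose $\nu, \nu' \in \spec X$, with $\nu'$ unambiguous, and let $s$ be
any $(\nu,\nu')$-step. Then either $\nu + s \in \spec X$, or there is a
$(\nu+s,\nu')$-step $t$ such that $\nu + s + t \in \spec X$.
\end{utheorem}

\begin{remark}
Every label is unambiguous if $K$ has no even orthogonal factor. In
general the hypothesis cannot be dropped, as we show in Section \ref{S4}.
If $\nu'$ has exactly $k$ rows in a factor $O(2k)$, one should replace
that factor by $SO(2k)$. Then $X$ is a sum of at most two simple modules,
and both labels arising from $\nu'$ are unambiguous in that factor.
\end{remark}

In the balanced case the exchange law becomes the basis exchange axiom
for a matroid on a partially ordered set of boxes, a notion going back to
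Dunstan, Ingleton, and Welsh \cite{DIW}. The second theorem records this,
together with its polyhedral consequences. A \emph{box} in $\Z^N$ is a
product of integer intervals, possibly unbounded.

\begin{utheorem}\label{TB}
Let $A$ be a balanced $K$-algebra and $X$ a simple $(A,K)$-module.
\begin{enumerate}
\item The sum $\nu([N])$ is constant on $\spec X$. If $\nu, \nu' \in
\spec X$, $\nu_i > \nu'_i$, and $\nu - \epsilon_i \in \Khat$, then $\nu -
\epsilon_i + \epsilon_j \in \spec X$ for some $j$ with $\nu_j < \nu'_j$.

\item Root strings are unbroken: if $\nu$ and $\nu + k(\epsilon_i -
\epsilon_j)$ lie in $\spec X$, so does $\nu + l(\epsilon_i - \epsilon_j)$
for $0 \leq l \leq k$.

\item If $\Pi \subset \Khat$ is a box that meets $\spec X$, then $\Pi
\cap \spec X$ is M-convex. Hence it is the set of all integer points of a
base polyhedron.

\item The set $\wt X$ of weights of a maximal torus of $K$ is M-convex.
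Thus, with $\rho(I) := \sup_{\mu \in \wt X} \mu(I)$,
\[
\wt X = \{ \mu \in \Z^N : \mu([N]) = \rho([N]),\ \mu(I) \leq \rho(I)\
\forall I \subset [N] \}.
\]
\end{enumerate}
If $A$ is any classical $K$-algebra and $K$ is connected, then $\wt X$ is
a jump system for every simple $(A,K)$-module $X$.
\end{utheorem}

The indices $i,j$ in (2) may belong to different factors of $K$. For
$U(p,q)$ the statement therefore covers both compact and noncompact
roots.

The third theorem shows that minimal $K$-types can be recognized by a
local test. Recall that $x \in \R^N$ is \emph{majorized} by $y$ if $x$
lies in the convex hull of the permutations of $y$.

\begin{utheorem}\label{TC}
Let $K$ be a product of general linear and symplectic groups, $A$ a
classical $K$-algebra, $X$ a simple $(A,K)$-module, and $\xi \in \Khat$.
\begin{enumerate}
\item Let $\varphi : \R \to \R$ be convex, and put $f(\nu) := \sum_i
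\varphi(\nu_i - \xi_i)$. Suppose $\nu \in \spec X$ satisfies $f(\nu) \leq
f(\eta)$ for all $\eta \in \spec X$ with $\| \eta - \nu \| \leq 2$. Then
$\nu$ minimizes $f$ on $\spec X$.

\item If $A$ is balanced, there is $\nu \in \spec X$ such that $\nu -
\xi$ is majorized by $\eta - \xi$ for every $\eta \in \spec X$.

\item If $A$ is balanced and $K = GL(n)$, then the labels occurring in $X
\otimes V_\xi^*$ have a least element in the dominance order.
\end{enumerate}
\end{utheorem}

\section{The exchange law}\label{S4}

The proof of Theorem \ref{TA} has two parts. The first concerns only
finite-dimensional representations of $K$. It says that an equivariant
map leading from $V_\eta$ to $V_{\nu'}$ can begin with any prescribed
step toward $\nu'$, provided we are free to choose which tensor factor
acts first. In the second part, simplicity of $X$ supplies a map for
which we have this freedom.

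\subsection{First steps of equivariant maps}

Let $T = U_1 \otimes \dots \otimes U_m$ be a tensor product of elementary
representations, and let $\eta, \kappa \in \Khat$ be adjacent. Write
$p_j \in \End_K(T \otimes V_\eta)$ for the projection of $U_j \otimes
V_\eta$ onto its $V_\kappa$-isotypic component, tensored with the
identity on the other factors. By \eqref{Epieri} this component is either
zero or irreducible.

\begin{prop}\label{Pfirst}
Suppose $\nu'$ is unambiguous and $\kappa - \eta$ is an
$(\eta,\nu')$-step. If $\phi \in \Hom_K(T \otimes V_\eta, V_{\nu'})$ is
nonzero, then $\phi p_j \neq 0$ for some $j$.
\end{prop}

We need two lemmas, in which $K$ has a single factor. Put $\Kt := O(2k)$
if $K = SO(2k)$, and $\Kt := K$ otherwise. Consider the algebra
\[
B := (\End T \otimes U(\lie{k}))^{\Kt},
\]
which acts on $T \otimes V_\eta$ and commutes with $K$. If $U_i = U_j$,
let $\sigma_{ij}$ interchange these two factors. If $U_i$ and $U_j$ are
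dual, let $c_{ij}$ be their contraction, and let $e_{ij}$ be $c_{ij}$
followed by the insertion of the canonical invariant in the same places.
Finally, choose bases $\{ x_\alpha \}, \{ x^\alpha \}$ of $\lie{k}$ that
are dual for the trace form, and set
\[
\Omega_i := \sum_\alpha x_\alpha^{(i)} \otimes x^\alpha \in B,
\]
where $x^{(i)}$ denotes the action of $x$ on $U_i$. These are the usual
operators of affine Schur--Weyl duality \cite{AS,Na}. The first lemma is
a standard consequence of invariant theory.

\begin{lemma}\label{Lgen}
The algebra $B$ is generated by $U(\lie{k})^{\Kt}$ and the elements
$\sigma_{ij}, e_{ij}, \Omega_i$.
\end{lemma}

\begin{proof}
Filter $B$ by the degree in $U(\lie{k})$. The associated graded algebra
consists of the $\Kt$-equivariant polynomial maps $\lie{k} \to \End T$,
and the symbol of $\Omega_i$ is $y \mapsto y^{(i)}$. Let $V$ be the
defining representation. Since $\lie{k}$ is a direct summand of $V
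\otimes V^*$, an equivariant map of degree $l$ is obtained by
substituting $y$ into an invariant of $\End T \otimes (V \otimes
V^*)^{\otimes l}$. By the first fundamental theorem, these invariants are
spanned by complete pairings of the tensor factors.

After the substitution, such a pairing consists of closed loops, each
contributing a factor $\pm \tr(y^r)$, and of $m$ strands joining the $2m$
factors of $\End T$, each carrying a power of $y$. So up to sign the map
is a product of traces times
\[
\prod_i (y^{(i)})^{a_i} \cdot D \cdot \prod_i (y^{(i)})^{b_i},
\]
where $D$ is a Brauer diagram (a walled one, for $GL(n)$). Every such $D$
is a product of elements $\sigma_{ij}$ and $e_{ij}$, and each $\tr(y^r)$
is the symbol of an element of $U(\lie{k})^{\Kt}$. The lemma follows by
induction on the degree.
\end{proof}

The next lemma is the only place where unambiguity is used.

\begin{lemma}\label{Lsimple}
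If $\nu'$ is unambiguous, the $B$-module $H := \Hom_K(V_{\nu'}, T \otimes
V_\eta)$ is simple or zero.
\end{lemma}

\begin{proof}
For a reductive group $G$, a nonzero multiplicity space of a
finite-dimensional $G$-module $M$ is simple over $\End_G(M)$. We reduce
to this fact using two observations. Let $E$ be an irreducible
$\Kt$-module.

(a) If $E$ is irreducible over $\lie{k}$, then $U(\lie{k}) \to \End E$ is
onto. Taking invariants, $B$ maps onto $\End_{\Kt}(T \otimes E)$.

(b) Otherwise $\Kt = O(2k)$ and $E = E^+ \oplus E^-$, where $E^\pm$ are
nonisomorphic irreducible $\lie{k}$-modules interchanged by $\Kt$. Then
$U(\lie{k})$ maps onto $\End E^+ \times \End E^-$. Taking invariants, $B$
maps onto $\End_{SO(2k)}(T \otimes E^+)$.

If $K = \Kt$ and $V_\eta$ is irreducible over $\lie{k}$, apply (a). If $K
= O(2k)$ and $V_\eta = E^+ \oplus E^-$, Frobenius reciprocity gives a
$B$-linear isomorphism
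\[
H \cong \Hom_{SO(2k)}(V_{\nu'}, T \otimes E^+).
\]
Since $\nu'$ is unambiguous, $V_{\nu'}$ is irreducible over $SO(2k)$, and
(b) applies.

Now let $K = SO(2k)$. If $\eta_k \neq 0$, apply (b) with $E^+ = V_\eta$.
If $\eta_k = 0$, then $V_\eta$ extends to a $\Kt$-module $E$, and
\[
H \cong \Hom_{\Kt}(\Ind_K^{\Kt} V_{\nu'}, T \otimes E).
\]
The induced module is irreducible because $\nu'_k \neq 0$, and (a)
applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pfirst}]
Choose Hermitian inner products on $V_\eta$, $V_{\nu'}$, and the $U_j$
that are invariant under a maximal compact subgroup of $K$. The $p_j$ are
then self-adjoint. Passing from $\phi$ to its adjoint, we must show that
\[
Z_T := \{ \psi \in H : p_j \psi = 0 \ \forall j \} = 0, \qquad
\text{where } H := \Hom_K(V_{\nu'}, T \otimes V_\eta).
\]
The space $H$ is a tensor product over the factors of $K$, and the
nonzero $p_j$ act only in the factor where $\kappa$ differs from $\eta$.
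So we may assume that $K$ has one factor. We use induction on $m$. If $m
= 0$ then $H = 0$, since $\eta \neq \nu'$. We will show that $Z_T$ is a
$B$-submodule of $H$, and that it is proper when $H \neq 0$. Lemma
\ref{Lsimple} then completes the proof.\medskip

\noindent \textbf{Step 1: contractions kill $Z_T$.}
Let $T'$ be obtained from $T$ by deleting two dual factors $U_i, U_j$.
The map $c_{ij}$ commutes with $p_l$ for $l \neq i,j$. Hence it sends
$Z_T$ into $Z_{T'}$, which is zero by induction. In particular $e_{ij}
Z_T = 0$. Also $Z_T$ is stable under the $\sigma_{ij}$, which permute the
$p_l$ by conjugation, and under $U(\lie{k})^{\Kt}$, which acts on
$V_\eta$ by scalars.\medskip

\noindent \textbf{Step 2: $Z_T$ is stable under each $\Omega_i$.}
Let $U$ be the elementary representation with $V_\kappa \subset U \otimes
V_\eta$, so that $p_j = 0$ unless $U_j = U$. Put $U_0 := U^*$, and regard
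$V_\eta$ as a submodule of $U_0 \otimes V_\kappa$. If $U_j = U$, the
contraction
\[
c_{j0} : U_j \otimes U_0 \otimes V_\kappa \to V_\kappa
\]
is nonzero on $U_j \otimes V_\eta$, since its restriction corresponds by
duality to the inclusion of $V_\eta$. As \eqref{Epieri} is
multiplicity-free, $c_{j0}$ and $p_j$ have the same kernel on $T \otimes
V_\eta$. Therefore
\begin{equation}\label{EZ}
Z_T = \{ \psi \in H : c_{j0} \psi = 0 \text{ whenever } U_j = U \}.
\end{equation}

Let $\psi \in Z_T$. Since $\Omega_i$ is a $K$-endomorphism of $U_i
\otimes V_\eta$, it commutes with $p_i$, and so $p_i \Omega_i \psi = 0$.
It remains to see that $c_{j0} \Omega_i \psi = 0$ when $j \neq i$ and
$U_j = U$. Write $\Omega_i = \Omega_{i0} + \Omega_{i\kappa}$, where the
two terms act on $U_i \otimes U_0$ and on $U_i \otimes V_\kappa$. The
second term commutes with $c_{j0}$, so it contributes zero. The first is
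a linear combination of those of $\sigma_{i0}$ and $e_{i0}$ that are
defined. Now $e_{i0} \psi = 0$ by \eqref{EZ}. Moreover $c_{j0}
\sigma_{i0} \psi$ equals $\pm c_{ij} \psi$ up to a reordering of the
remaining factors, and this vanishes by Step 1. Hence $\Omega_i \psi \in
Z_T$.

By Steps 1 and 2 and Lemma \ref{Lgen}, $Z_T$ is a $B$-submodule of
$H$.\medskip

\noindent \textbf{Step 3: $Z_T$ is proper.}
Suppose $H \neq 0$. By \eqref{Epieri} there is a walk of length $m$ from
$\eta$ to $\nu'$. So $m = \| \eta - \nu' \| + 2r$ for an integer $r \geq
0$. Construct another walk of length $m$ as follows: go from $\eta$ to
$\kappa$, continue to $\nu'$ in $\| \eta - \nu' \| - 1$ moves by Lemma
\ref{Lwalk}, and then make $r$ round trips to a label adjacent to $\nu'$.
For $GL(n)$ the two walks have the same number of upward moves, because
this number is determined by the length and the endpoints.

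We can thus match the moves of the new walk with the factors of $T$.
Applying \eqref{Epieri} along the walk gives an embedding $\psi \in H$
whose image passes through $V_\kappa \subset U_j \otimes V_\eta$, where
$U_j$ is the factor matched with the first move. Then $p_j \psi = \psi
\neq 0$, so $Z_T \neq H$.
\end{proof}

\subsection{Proof of Theorem \ref{TA}}

The last part of the following argument is modeled on the alternating
walk proof that the degree sequences of subgraphs form a jump system
\cite{BC}. A generator of $A$ plays the part of an edge, and its two
elementary factors are the ends of the edge.

\begin{proof}[Proof of Theorem \ref{TA}]
Put $\kappa := \nu + s$. The $\nu$-isotypic component of $X$ generates
$X$ over $A$, by simplicity. So there are $K$-maps $\iota : V_\nu \to X$
and $\pi : X \to V_{\nu'}$, and indices $a_1, \dots, a_r$, such that
\[
\pi(P_{a_1} \cdots P_{a_r} \, \iota(V_\nu)) \neq 0.
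\]
Fix $\iota$ and $\pi$, and choose the indices so that $d_{a_1} + \dots +
d_{a_r}$ is as small as possible. Let $T_j \twoheadrightarrow P_{a_j}$ be
a tensor product of at most two elementary representations, and write
$T_J := \bigotimes_{j \in J} T_j$ for $J \subset [r]$. We obtain a
nonzero $K$-map
\[
\phi : T_{[r]} \otimes V_\nu \to V_{\nu'}, \qquad u_1 \otimes \dots
\otimes u_r \otimes v \mapsto \pi(u_1 \cdots u_r \, \iota(v)).
\]
Interchanging two neighboring elements $u_j$ changes their product by a
fixed sign and by terms of smaller total degree. The latter contribute
zero, by minimality. So up to sign, $\phi$ does not depend on the order
in which the $u_j$ are applied to $X$.

Call a pair $(J,\eta)$, with $J \subset [r]$ and $\eta \in \Khat$,
\emph{live} if there is a copy of $V_\eta$ in $T_J \otimes V_\nu$ such
that $\phi$ is nonzero on $T_{[r] \setminus J} \otimes V_\eta$. If we
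apply the $u_j$ with $j \in J$ first, then $\phi$ factors through a
$K$-map $T_J \otimes V_\nu \to X$, which cannot vanish on this copy of
$V_\eta$. Hence
\begin{equation}\label{Elive}
(J,\eta) \text{ is live} \quad \Longrightarrow \quad \eta \in \spec X.
\end{equation}

Consider the live pairs $(J,\eta)$ for which $\eta$ is adjacent to
$\kappa$ and $\| \eta - \nu' \| > \| \kappa - \nu' \|$. One such pair is
$(\emptyset, \nu)$. Choose one with $|J|$ maximal, and apply Proposition
\ref{Pfirst} to the nonzero restriction
\[
\phi : T_{[r] \setminus J} \otimes V_\eta \to V_{\nu'}.
\]
We get an index $j \notin J$ and an elementary factor $U$ of $T_j$, such
that $\phi$ stays nonzero when $U \otimes V_\eta$ is replaced by its
summand $V_\kappa$.

If $T_j = U$, then $(J \cup \{ j \}, \kappa)$ is live, and $\kappa \in
\spec X$ by \eqref{Elive}. Otherwise $T_j$ has a second elementary factor
$U'$. Decomposing $U' \otimes V_\kappa$ by \eqref{Epieri}, we find a
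label $\eta'$ adjacent to $\kappa$ such that $(J \cup \{ j \}, \eta')$ is
live. The distances from $\eta'$ and $\kappa$ to $\nu'$ differ by exactly
one, so the maximality of $|J|$ forces $\| \eta' - \nu' \| < \| \kappa -
\nu' \|$. Thus $t := \eta' - \kappa$ is a $(\kappa,\nu')$-step, and $\nu
+ s + t = \eta' \in \spec X$ by \eqref{Elive}.
\end{proof}

\subsection*{Concluding remarks: negative results}

The hypothesis on $\nu'$ is needed. Let $K = O(2) \times GL(1) \cong O(2)
\times SO(2) \subset O(4)$ and $A = U(\lie{so}_4)$, and let $X$ be the
irreducible $O(4)$-module with label $(2,2)$. Its weights are $(\pm j,
j)$ for $|j| \leq 2$. Take $\nu = (1,0;-1)$, $\nu' = (2,0;2)$, and $s =
\epsilon_1$. Then neither $(2,0;-1)$ nor $(2,0;0)$ lies in $\spec X$.

Tensors of degree three cannot be allowed either. The adjoint
representation of $G_2$, restricted to $Sp(2) \times Sp(2)$, has spectrum
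$\{ (2,0), (0,2), (3,1) \}$. The exchange law fails for $\nu = (0,2)$ and
$\nu' = (2,0)$.

Finally, the conclusion cannot be strengthened to convexity. For $K =
Sp(4)$, the simple $\lie{k} \oplus \lie{k}$-module $V_{(1,1)} \otimes
V_{(1,1)}$ has spectrum $\{ (0,0), (2,0), (2,2) \}$, which omits $(1,1)$.
There is also a balanced example. Let $K = GL(V) \times GL(W)$ with $\dim
V = \dim W = 2$. Then $\bigwedge (V \otimes W^*)$ is simple over its
Clifford algebra. Its spectrum contains $0$ and $(2,2;-2,-2)$, but not
$(1,1;-1,-1)$. We do not know whether such holes can occur for $U(p,q)$
or $GL(n,\C)$. In particular, we do not obtain a new proof of Theorem
\ref{Ttensor}(1).

\section{Root strings and half-space representations}\label{S5}

\begin{proof}[Proof of Theorem \ref{TB}]
In the balanced case every label is unambiguous.

(1) Embed $\C^\times$ in $K$ as the scalars, diagonally in all factors.
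It acts on $V_\nu$ with weight $\nu([N])$, and it acts trivially on $A$.
Its eigenspaces in $X$ are therefore submodules, so there is only one. It
follows that the first alternative in Theorem \ref{TA} never occurs, and
that in the second, $s$ and $t$ have opposite signs. Now take $s =
-\epsilon_i$.

(2) Let $k \geq 1$, $i \neq j$, and $\nu' := \nu + k(\epsilon_i -
\epsilon_j)$. A $(\nu,\nu')$-step $s$ exists by Lemma \ref{Lwalk}. Both
$s$ and the step $t$ given by Theorem \ref{TA} lie in $\{ \epsilon_i,
-\epsilon_j \}$, and they have opposite signs. So $\nu + \epsilon_i -
\epsilon_j \in \spec X$, and we conclude by induction on $k$.

(3) Let $\nu, \nu' \in \Pi \cap \spec X$. Every integer vector lying
coordinatewise between $\nu$ and $\nu'$ belongs to $\Pi$, and hence to
$\Khat$. So every unit move from $\nu$ toward $\nu'$ is a
$(\nu,\nu')$-step, and the label produced by Theorem \ref{TA} lies in
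$\Pi$. Thus $\Pi \cap \spec X$ is a jump system. It is M-convex by (1),
and Theorem \ref{Tmurota} applies.

We next prove the last assertion of the theorem. Let $K$ be connected,
with maximal torus $S = GL(1)^N$, and form the smash product $A' := A
\rtimes U(\lie{k})$. As its generating subspaces take the lines spanned
by weight bases of the $P_a$, with the degrees $d_a$, and by a weight
basis of $\lie{k}$, with degree one. Each of these weights is a sum of at
most two vectors $\pm \epsilon_i$. Since $[\lie{k}, P_a] \subset P_a$ and
$[\lie{k}, \lie{k}] \subset \lie{k}$, this makes $A'$ a classical
$S$-algebra. A $\lie{k}$-stable subspace of $X$ is $K$-stable, so $X$ is
a simple $(A',S)$-module. Its spectrum is $\wt X$, and $\widehat{S} =
\Z^N$. By Theorem \ref{TA}, $\wt X$ is a jump system.

(4) If $A$ is balanced, the coordinate sum is constant on $\wt X$ by (1).
So this jump system is M-convex, and Theorem \ref{Tmurota} gives the
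formula.
\end{proof}

\section{Minimum elements of the spectrum}\label{S6}

For jump systems in $\Z^N$, a local-to-global principle for separable
convex functions is due to Ando, Fujishige, and Naitoh \cite{AFN}. Least
majorized elements of polymatroids were studied by Tamir \cite{Ta}. In
our setting only steps that preserve dominance are available. The reason
these suffice is that, for dominant $\xi$, a cheapest step can always be
chosen among them.

\begin{proof}[Proof of Theorem \ref{TC}]
(1) Suppose that some $\nu' \in \spec X$ has $f(\nu') < f(\nu)$, and
choose it with $\| \nu - \nu' \|$ minimal. Put
\[
c(i,j) := \varphi(j - \xi_i) - \varphi(j - 1 - \xi_i).
\]
Since $\varphi$ is convex and $\xi$ is dominant, $c(i,j)$ is weakly
increasing in $j$, and also in $i$ within each factor of $K$. Let
$\mathcal{D}$ be the set of pairs $(i,j)$ with $\min(\nu_i,\nu'_i) < j
\leq \max(\nu_i,\nu'_i)$. Define $g : \mathcal{D} \to \R$ by $g(i,j) :=
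c(i,j)$ if $\nu_i < \nu'_i$, and $g(i,j) := -c(i,j)$ otherwise. Each move
in a shortest walk from $\nu$ to $\nu'$ changes $f$ by the corresponding
value of $g$. In particular
\[
\sum_{b \in \mathcal{D}} g(b) = f(\nu') - f(\nu) < 0.
\]
Let $g_-$ and $g_+$ be the least and greatest values of $g$. Then $g_- <
0$.

We claim that some $(\nu,\nu')$-step $s$ satisfies $f(\nu + s) = f(\nu) +
g_-$. Let $g(i,j) = g_-$. If $\nu_i < \nu'_i$, let $i'$ be the smallest
index in the same factor with $\nu_{i'} = \nu_i$. Then $\nu +
\epsilon_{i'} \in \Khat$, $\nu_{i'} < \nu'_{i'}$, and $c(i', \nu_i + 1)
\leq c(i,j)$. So $s = \epsilon_{i'}$ works. If $\nu_i > \nu'_i$, let $i'$
be the largest index in the same factor with $\nu_{i'} = \nu_i$. Then
$\nu_{i'} > \nu'_{i'}$, $\nu - \epsilon_{i'} \in \Khat$, and $c(i',\nu_i)
\geq c(i,j)$. So $s = -\epsilon_{i'}$ works. This proves the claim.
Interchanging $\nu$ and $\nu'$ in this argument, we also get a
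$(\nu',\nu)$-step $s'$ with $f(\nu' + s') = f(\nu') - g_+$.

Apply Theorem \ref{TA} to $s'$. It gives $\eta' \in \spec X$, strictly
closer to $\nu$ than $\nu'$ is, such that $f(\nu') - f(\eta')$ equals
$g_+$ or $g_+ + g(b)$ for some $b \in \mathcal{D}$. By the choice of
$\nu'$ we have $f(\eta') \geq f(\nu) > f(\nu')$. In both cases,
\[
g_+ + g_- < 0.
\]
Now apply Theorem \ref{TA} to $s$. It gives $\eta \in \spec X$ with $\|
\eta - \nu \| \leq 2$, such that $f(\eta) - f(\nu)$ equals $g_-$ or is at
most $g_- + g_+$. So $f(\eta) < f(\nu)$, contrary to the hypothesis.

(2) Choose $\nu \in \spec X$ minimizing the nonnegative integer $\sum_i
(\nu_i - \xi_i)^2$, and put $x := \nu - \xi$. By Theorem \ref{TB}(1), any
other element of $\spec X$ within distance two of $\nu$ has the form $\nu
+ \epsilon_i - \epsilon_j$ with $i \neq j$. For each such element,
minimality gives $x_i + 1 \geq x_j$. Hence
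\[
\varphi(x_i + 1) - \varphi(x_i) \geq \varphi(x_j) - \varphi(x_j - 1)
\]
for every convex $\varphi$. By (1),
\[
\sum_i \varphi(\nu_i - \xi_i) \leq \sum_i \varphi(\eta_i - \xi_i)
\]
for all $\eta \in \spec X$ and all convex $\varphi$. This is the
Hardy--Littlewood--P\'olya criterion for $\nu - \xi$ to be majorized by
$\eta - \xi$.

(3) By Theorem \ref{Ttensor}(2), the least label in $V_\eta \otimes
V_\xi^*$ is the decreasing rearrangement of $\eta - \xi$. On decreasing
vectors, majorization is the dominance order. So the decreasing
rearrangement of $\nu - \xi$, with $\nu$ as in (2), is the least label in
$X \otimes V_\xi^*$.
\end{proof}

\section{Examples: real groups, highest weight modules, and Hecke
algebras}\label{S7}

\subsection{Real classical groups}

Let $G_\R$ be one of the groups in the table below. Let $K$ be its
complexified maximal compact subgroup, and $\lie{g} = \lie{k} \oplus
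\lie{p}$ its complexified Lie algebra. We write $V, W$ for the defining
representations of the factors of $K$.
\[
\begin{array}{l|l|l}
G_\R & K & \lie{p}\\ \hline
GL(n,\C) & GL(n) & V \otimes V^*\\
U(p,q) & GL(p) \times GL(q) & (V \otimes W^*) \oplus (W \otimes V^*)\\
\hline
Sp(2n,\R) & GL(n) & S^2 V \oplus S^2 V^*\\
O^*(2n) & GL(n) & \bigwedge^2 V \oplus \bigwedge^2 V^*\\
GL(n,\mathbb{H}) & Sp(2n) & \bigwedge^2 V\\
Sp(2n,\C) & Sp(2n) & S^2 V\\
Sp(p,q) & Sp(2p) \times Sp(2q) & V \otimes W\\ \hline
GL(n,\R) & O(n) & S^2 V\\
O(n,\C) & O(n) & \bigwedge^2 V\\
O(p,q) & O(p) \times O(q) & V \otimes W
\end{array}
\]
In each case $U(\lie{g})$ is a classical $K$-algebra, and in the first
two it is balanced. The $K$-finite vectors of an irreducible admissible
representation form a simple $(U(\lie{g}),K)$-module. This gives the
following.

\begin{cor}
The $K$-types of every irreducible admissible representation of a group
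in the table satisfy Theorem \ref{TA}. For the first seven families they
satisfy Theorem \ref{TC}(1). For $GL(n,\C)$ and $U(p,q)$ they satisfy
Theorems \ref{TB} and \ref{TC}(2), and for $GL(n,\C)$ also Theorem
\ref{TC}(3).
\end{cor}

Definition \ref{Dalg} does not require the action of $\lie{k} \subset A$
on $X$ to be the derivative of the action of $K$. We may therefore twist
the latter by a character. For instance, the genuine representations of
the metaplectic group are covered after twisting by $\det^{1/2}$.

\subsection{Highest weight modules and superalgebras}

Let $\lie{g}$ be one of $\lie{gl}(m|n)$, $\lie{q}(n)$, $\lie{p}(n)$, or
$\lie{osp}(m|2n)$. These include the classical Lie algebras. Let $\lie{k}
\subset \lie{g}_{\bar 0}$ be a Levi subalgebra that is a sum of general
linear and symplectic algebras in the standard coordinates, and let $K$
be the corresponding classical group. Suppose $X$ is a simple weight
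module on which $\lie{k}$ acts locally finitely, for example a simple
object of the corresponding parabolic category $\mathcal{O}$. The weights
of $X$ lie in one coset of $\Z^N$. So after a twist by a character of
$\lie{k}$, $X$ is a simple $(U(\lie{g}),K)$-module.

\begin{cor}
The highest weights of the $\lie{k}$-submodules of $X$ satisfy Theorems
\ref{TA} and \ref{TC}(1), and $\wt X$ is a translate of a jump system.
For $\lie{gl}(m|n)$ and $\lie{q}(n)$, Theorem \ref{TB} holds as well.
\end{cor}

Take $\lie{k}$ to be a Cartan subalgebra of $\lie{g}_{\bar 0}$. Then the
corollary says that the support of any simple weight module over
$\lie{gl}(m|n)$ or $\lie{q}(n)$ is, after translation, the set of all
integer points of a base polyhedron. The weight spaces may be
infinite-dimensional. For highest weight modules over $\lie{gl}_n$ this
recovers Theorem \ref{Tkhare}.

\subsection{Yangians and degenerate affine Hecke algebras}

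The Yangian $Y(\lie{gl}_n)$ is a balanced $GL(n)$-algebra. Indeed, for
each $r \geq 1$ the generators $t_{ij}^{(r)}$ span a copy of $V \otimes
V^*$. If they are given degree $r$, the defining relations show that
$[t_{ij}^{(r)}, t_{kl}^{(r')}]$ has degree at most $r + r' - 1$. All
three main theorems therefore apply to the $\lie{gl}_n$-types of
finite-dimensional simple $Y(\lie{gl}_n)$-modules.

Let $M$ be a simple module over the degenerate affine Hecke algebra of
the symmetric group $S_d$. For $n > d$, the Drinfeld functor makes
$(\C^n)^{\otimes d} \otimes_{S_d} M$ into a simple $Y(\lie{gl}_n)$-module
\cite{Ar,Dr}. By Schur--Weyl duality its spectrum is the set of
partitions labeling the Specht modules in $M$. Theorem \ref{TB}(1) now
reads as follows.

\begin{cor}
Suppose the Specht modules of $\nu$ and $\nu'$ occur in $M$, and let $b$
be a removable box of $\nu$ that is not in $\nu'$. Then there is a box
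$b'$ of $\nu'$, not in $\nu$, such that $(\nu \setminus \{ b \}) \cup \{
b' \}$ is a Young diagram whose Specht module occurs in $M$.
\end{cor}

\begin{thebibliography}{DMP}

\bibitem[AFN]{AFN}
K.~Ando, S.~Fujishige, and T.~Naitoh, \emph{A greedy algorithm for
minimizing a separable convex function over a finite jump system},
J. Oper. Res. Soc. Japan \textbf{38} (1995).

\bibitem[Ar]{Ar}
T.~Arakawa, \emph{Drinfeld functor and finite-dimensional representations
of Yangian}, Comm. Math. Phys. \textbf{205} (1999).

\bibitem[AS]{AS}
T.~Arakawa and T.~Suzuki, \emph{Duality between $\lie{sl}_n(\C)$ and the
degenerate affine Hecke algebra}, J. Algebra \textbf{209} (1998).

\bibitem[BC]{BC}
A.~Bouchet and W.~H. Cunningham, \emph{Delta-matroids, jump systems, and
bisubmodular polyhedra}, SIAM J. Discrete Math. \textbf{8} (1995).

\bibitem[Br]{Br}
P.~Br\"and\'en, \emph{Polynomials with the half-plane property and
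matroid theory}, Adv. Math. \textbf{216} (2007).

\bibitem[DK]{DK}
G.~Dhillon and A.~Khare, \emph{The weights of simple modules in Category
$\mathcal{O}$ for Kac--Moody algebras}, J. Algebra \textbf{603} (2022).

\bibitem[DMP]{DMP}
I.~Dimitrov, O.~Mathieu, and I.~Penkov, \emph{On the structure of weight
modules}, Trans. Amer. Math. Soc. \textbf{352} (2000).

\bibitem[Dr]{Dr}
V.~G. Drinfeld, \emph{Degenerate affine Hecke algebras and Yangians},
Funct. Anal. Appl. \textbf{20} (1986).

\bibitem[DIW]{DIW}
F.~D.~J. Dunstan, A.~W. Ingleton, and D.~J.~A. Welsh,
\emph{Supermatroids}, in: Combinatorics (Oxford, 1972), Inst. Math.
Appl., 1972.

\bibitem[GW]{GW}
R.~Goodman and N.~R. Wallach, \emph{Symmetry, representations, and
invariants}, Graduate Texts in Mathematics 255, Springer, 2009.

\bibitem[KV]{KV}
M.~Kashiwara and M.~Vergne, \emph{$K$-types and singular spectrum}, in:
Noncommutative harmonic analysis, Lecture Notes in Math. 728, Springer,
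1979.

\bibitem[Kh1]{Kh1}
A.~Khare, \emph{Faces and maximizer subsets of highest weight modules},
J. Algebra \textbf{455} (2016).

\bibitem[Kh2]{Kh2}
A.~Khare, \emph{Standard parabolic subsets of highest weight modules},
Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem[KT]{KT}
A.~Knutson and T.~Tao, \emph{The honeycomb model of $GL_n(\C)$ tensor
products I: proof of the saturation conjecture}, J. Amer. Math. Soc.
\textbf{12} (1999).

\bibitem[Mu]{Mu}
K.~Murota, \emph{Discrete convex analysis}, SIAM, 2003.

\bibitem[Na]{Na}
M.~Nazarov, \emph{Young's orthogonal form for Brauer's centralizer
algebra}, J. Algebra \textbf{182} (1996).

\bibitem[OAI]{OAI}
OpenAI, \emph{Tensor saturation for even spin groups}, preprint,
September 2026, \texttt{github.com/openai/math}.

\bibitem[PRV]{PRV}
K.~R. Parthasarathy, R.~Ranga Rao, and V.~S. Varadarajan,
\emph{Representations of complex semi-simple Lie groups and Lie
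algebras}, Ann. of Math. \textbf{85} (1967).

\bibitem[Ta]{Ta}
A.~Tamir, \emph{Least majorized elements and generalized polymatroids},
Math. Oper. Res. \textbf{20} (1995).

\bibitem[Vo1]{Vo1}
D.~A. Vogan, Jr., \emph{Singular unitary representations}, in:
Noncommutative harmonic analysis and Lie groups, Lecture Notes in Math.
880, Springer, 1981.

\bibitem[Vo2]{Vo2}
D.~A. Vogan, Jr., \emph{This is what I do (restrict representations to
compact subgroups)}, lecture slides, March 2021.

\bibitem[We]{We}
H.~Wenzl, \emph{On the structure of Brauer's centralizer algebras}, Ann.
of Math. \textbf{128} (1988).

\end{thebibliography}
\end{document}
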